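\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\O}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
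\newcommand{\calM}{\mathcal{M}}
\renewcommand{\d}{\,\mathrm{d}}

\title{Diophantine Exponents for $\mathrm{SL}(n)$ at Every Base Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kappa(x_0)$ be the Diophantine exponent of the $\SL_n(\Z[1/p])$-orbit of a point $x_0\in\SL_n(\R)/\SO_n(\R)$. It is known to take the optimal value $1$ for almost every $x_0$, and Jana and Kamber conjectured that it does so for every $x_0$. For $n\ge3$ we prove unconditionally that $\kappa(x_0)\le 1+O(1/n^2)$ for \emph{every} $x_0$, where the previous bound was $n-1$. We also prove the conjecture for all $n$ assuming the Generalized Ramanujan Conjecture at $p$. The main tool is an inequality which compares the effect of a Hecke operator on a positive measure with that of the heat flow. It controls the residual spectrum and the degenerate Eisenstein series without any pointwise bound for them.
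\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Theorems}
Fix a prime $p$ and an invariant Riemannian distance $\dist$ on $\H^n:=\SL_n(\R)/\SO_n(\R)$. Every orbit of $\SL_n(\Z[1/p])$ in $\H^n$ is dense, and we ask how quickly a prescribed orbit fills the space. The \emph{height} $\mathrm{ht}(\gamma)$ of $\gamma\in\SL_n(\Z[1/p])$ is the least $k\ge0$ for which $p^k\gamma$ is integral. We use the exponents of Ghosh--Gorodnik--Nevo \cite{GGN}, normalized as by Jana--Kamber \cite{JK}.

\begin{defn}
For $x,x_0\in\H^n$, let $\kappa(x,x_0)$ be the infimum of those $\zeta$ for which the system
\[
\dist(x,\gamma x_0)\le\varepsilon,\qquad \mathrm{ht}(\gamma)\le\zeta\,\frac{n+2}{2n}\log_p(\varepsilon^{-1})
\]
has a solution $\gamma\in\SL_n(\Z[1/p])$ for all sufficiently small $\varepsilon>0$. Let $\kappa(x_0)$ be the essential supremum of $\kappa(x,x_0)$ over $x$, and $\kappa$ its essential supremum over $(x,x_0)$.
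\end{defn}

Comparing volumes gives $\kappa(x_0)\ge1$ for every $x_0$, and an upper bound valid for all $\kappa(x_0)$ is also an upper bound for $\kappa$.

Throughout, $\theta=\theta_n\in[0,1/2)$ is any bound towards the Generalized Ramanujan Conjecture (GRC) at $p$. By this we mean that for all $a\le n$, the Satake parameters at $p$ of every unitary, everywhere unramified cuspidal representation of $\GL(a)$ over $\Q$ have modulus in $[p^{-\theta},p^{\theta}]$. The GRC allows $\theta=0$. The following is known.

\begin{theorem}[\cite{GGN}, \cite{JK}, \cite{AJ}]\label{thm:known}
Let $n\ge3$.
\begin{enumerate}
\item \textup{(Ghosh--Gorodnik--Nevo)} $\kappa(x_0)\le n-1$ for every $x_0$.
\item \textup{(Jana--Kamber)} $\kappa\le1+\frac{2\theta}{n-1-2\theta}$. If $n=3$ then $\kappa=1$, and under the GRC also $\kappa(x_0)=1$ for every $x_0$.
\item \textup{(Assing--Jana)} $\kappa=1$ for $n\ge4$.
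\end{enumerate}
\end{theorem}

So almost every orbit is optimal. The proofs of the bounds for $\kappa$ average over $x_0$, however, and give no information on a prescribed orbit, such as that of the identity. Jana and Kamber \cite[\S1.1]{JK} conjecture that $\kappa(x_0)=1$ for every $x_0$, and point out that for $n\ge4$ this is open even under the GRC. As far as we know, part (1) is still the best unconditional bound that holds at every point. (The case $n=2$ has recently been studied by Assing and Humphries \cite{AH} through spectral fourth moments. We do not consider it here.)

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge3$. For every $x_0\in\H^n$,
\[
\kappa(x_0)\le1+\frac{2}{n+2}\cdot\frac{2\theta}{n-1-2\theta}.
\]
\end{theorem}

Thus the bound of Jana and Kamber holds at every base point, with its excess over $1$ divided by $(n+2)/2$.

\begin{remark}
By \cite{KS,BB,LRS} one may take $\theta_3=\frac5{14}$, $\theta_4=\frac9{22}$, and $\theta_n=\frac12-\frac1{n^2+1}$ for $n\ge5$. Hence, unconditionally and for every $x_0$,
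\[
\kappa(x_0)\le\begin{cases}
11/9&\text{for }n=3,\\
9/8&\text{for }n=4,\\
1+\dfrac{2(n+1)}{n(n-1)(n+2)}&\text{for }n\ge5.
\end{cases}
\]
\end{remark}

The case $\theta=0$ gives the conjecture under the GRC.

\begin{theorem}\label{thm:GRC}
Let $n\ge3$ and assume the GRC at $p$ for $\GL(a)$, $a\le n$. Then $\kappa(x_0)=1$ for every $x_0\in\H^n$.
\end{theorem}

\subsection{Almost-covering and smoothing}
Let $\X_0:=\PGL_n(\Z)\backslash\H^n$, the space of lattices in $\R^n$ up to similarity. Its dimension is $d:=(n+2)(n-1)/2$. For a power $N$ of $p$, the Hecke operator $T_N$ sends the point mass $\delta_L$ at a lattice $L$ to the average of the point masses at its sublattices of index $N$. There are $\asymp N^{n-1}$ of these. Roughly, $\kappa(x_0)=1$ means that the $\varepsilon$-balls around them almost cover $\X_0$ once $N^{n-1}$ slightly exceeds $\varepsilon^{-d}$.

We measure how well a finitely supported measure $\mu\ge0$ on $\X_0$ is spread out at scale $\varepsilon$ by its \emph{energy}
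\[
E(\mu,\varepsilon):=\|e^{-\varepsilon^2\Delta}\mu\|_{L^2(\X_0)}^2,\qquad0<\varepsilon\le1,
\]
where $\Delta\ge0$ is the Laplacian. For $\varepsilon>1$ we put $E(\mu,\varepsilon):=E(\mu,1)$.

\begin{theorem}\label{thm:smoothing}
For every finitely supported $\mu\ge0$, every power $N$ of $p$, and all $\varepsilon,\eta>0$,
\[
E(T_N\mu,\varepsilon)\ll_\eta N^\eta\max_{1\le M\le N}\Big(\frac NM\Big)^{-(n-1-2\theta)}E\big(\mu,\varepsilon M^{2/(n+2)}\big).
\]
Here $M$ is real, and the implied constant is independent of $\mu$, $N$ and $\varepsilon$.
\end{theorem}

The term $M=1$ is what one would get if the whole spectrum obeyed the bound $\theta$. The term $M=N$ is the effect of replacing each $\varepsilon$-ball by a ball with $N^{n-1}$ times its volume.

\subsection{Outline of the proof}
Even under the GRC, the spectrum of $L^2(\X_0)$ is far from tempered, because of the residual forms and the Eisenstein series induced from them. We call this part \emph{non-generic}. The approach of \cite[\S8]{JK} needs pointwise bounds for these forms, which are not available for $n\ge4$; see \cite[Remark 8.2]{JK}.

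We use positivity instead. By the classification of M{\oe}glin and Waldspurger, the imaginary part of the archimedean parameter of a non-generic form has repeated entries, and more of them when the Hecke eigenvalues are larger. Suppose such forms dominate the energy of $T_N\mu$. After rescaling we obtain a measure on symmetric matrices which is supported on matrices with multiple eigenvalues, and whose Fourier transform is non-negative. This support is curved, and a wave packet argument of the kind used in Fourier restriction theory shows that the measure must have large mass near the origin. So the energy was already large at a coarser scale. Applying this at a suitable extremal scale proves Theorem~\ref{thm:smoothing}, and with it Theorem~\ref{thm:GRC}.

The factor $2/(n+2)$ in Theorem~\ref{thm:main} comes from a second ingredient: away from the cusp, the sublattices of index $q$ in any fixed lattice are essentially $q^{-2/n}$-separated. We encode a close pair by the graph of an almost isometry, and count these graphs with the height functions of Eskin--Margulis--Mozes \cite{EMM} for $\O(n,n)$. Height functions with critical exponents appear in \cite{KKLM}, and the dynamical approach to counting rational points near a manifold is in the spirit of \cite{BY}. As a result, nothing is lost up to index $\varepsilon^{-n/2}$, and $\theta$ enters only beyond that point.

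\subsection{Open Problems}
We do not prove $\kappa(x_0)=1$ unconditionally. The remaining loss is due to possible non-tempered cusp forms and the Eisenstein series induced from them. The density theorem of \cite{AJ} shows that such cusp forms are rare, but does not exclude that they are all unusually large at one point. Compare the local density conjecture in \cite[Remark 8.3]{JK}.

\subsection{Structure of the article}
Section~\ref{sec:prelim} contains the spectral preliminaries, and Section~\ref{sec:reduction} reduces the problem to an energy bound. Section~\ref{sec:euclid} treats measures on symmetric matrices. Theorems~\ref{thm:smoothing} and~\ref{thm:GRC} are proved in Section~\ref{sec:spectral}. Section~\ref{sec:count} contains the counting argument, and Section~\ref{sec:final} the proof of Theorem~\ref{thm:main}.

\subsection{Notation}
We put
\[
\beta:=\frac2{n+2},\qquad\omega:=n-1-2\theta,
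\]
so that $\beta d=n-1$. We write $x_0=g_0\SO_n(\R)$ and $L_0:=\Z^ng_0$, a lattice of covolume $1$. Implied constants may depend on $n$, $p$ and $\theta$, and on $x_0$ in statements that involve it. Compact groups carry their probability Haar measure.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Set-up}
Let $\fp$ be the space of real symmetric $n\times n$ matrices of trace zero, with inner product $\langle z,\xi\rangle=\mathrm{tr}(z\xi)$. Rescaling the metric does not affect the exponents, so we normalize it by $\dist(o,\exp(z)o)=|z|$, where $o$ is the identity coset and $z\in\fp$.

For a power $N$ of $p$, the number $\deg(N)$ of sublattices of index $N$ in $\Z^n$ satisfies
\begin{equation}\label{eq:deg}
N^{n-1}\le\deg(N)\ll N^{n-1}.
\end{equation}
On densities, $T_N$ is the operator called $T^*(N)$ in \cite{JK}. It is a contraction of $L^2(\X_0)$ and commutes with the heat flow.

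\subsection{Spectral Decomposition}
We use the theorems of Langlands and M{\oe}glin--Waldspurger \cite{MW1,MW2}; see \cite[\S4]{JK} for an account in the present setting. The spectrum of $L^2(\X_0)$ consists of representations $\pi$ attached to data $(\tau_1,b_1),\dots,(\tau_r,b_r)$. Here $\tau_i$ is a unitary, everywhere unramified cuspidal representation of $\GL(a_i)$, and $\sum a_ib_i=n$. At each place, the Langlands parameter of $\pi$ consists of the $n$ numbers
\begin{equation}\label{eq:param}
\lambda+\tfrac{b_i+1}2-u\qquad(1\le i\le r,\ 1\le u\le b_i),
\end{equation}
where $\lambda$ runs through the $a_i$ entries of the parameter of $\tau_i$. We call $\pi$ \emph{generic} if all $b_i=1$.

Let $\lambda_\pi\in\mathbb C^n$ be the parameter at infinity. Its entries have sum zero and bounded real parts. Let $\theta(\pi)$ be the largest absolute value of the real part of an entry of the parameter at $p$. For generic $\pi$ we have $\theta(\pi)\le\theta$.

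On $\pi$ the Laplacian acts by a scalar $\Delta_\pi\ge0$ and $T_N$ by a scalar $t_\pi(N)$, where
\begin{equation}\label{eq:scalars}
\Delta_\pi=|\Im\lambda_\pi|^2+O(1),\qquad|t_\pi(p^l)|^2\le(l+1)^{2n}p^{l(2\theta(\pi)+1-n)}.
\end{equation}
Indeed, up to complex conjugation, $p^{-l(n-1)/2}\deg(p^l)t_\pi(p^l)$ is the complete symmetric polynomial of degree $l$ in the Satake parameters.

Each $F\in L^2(\X_0)$ has a spectral measure $\nu_F$ on the set of $\pi$, of total mass $\|F\|_2^2$. Viewing $F$ as a function on $\PGL_n(\Z)\backslash\PGL_n(\R)$, we have
\begin{equation}\label{eq:coefficient}
\langle F(\cdot\,g),F\rangle=\int\varphi_{\lambda_\pi}(g)\d\nu_F(\pi),\qquad\varphi_\lambda(g):=\int_{\O(n)}a(kg)^{\lambda+\rho}\d k.
\end{equation}
Here $a(\cdot)$ is the Iwasawa projection, $\rho$ is the half sum of the positive roots, and $|\varphi_{\lambda_\pi}|\le1$. For fixed $z\in\fp$, $\log a(k\exp(\varepsilon z))$ is the diagonal part of $\varepsilon kzk^{-1}$ up to $O(\varepsilon^2)$. So as $\varepsilon\to0$, uniformly for $\varepsilon\lambda_\pi$ in a bounded set,
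\begin{equation}\label{eq:flat}
\varphi_{\lambda_\pi}(\exp(\varepsilon z))=\int_{\O(n)}e^{i\langle z,\,\varepsilon k^{-1}\diag(\Im\lambda_\pi)k\rangle}\d k+o(1).
\end{equation}

\subsection{The Non-generic Spectrum and Multiple Eigenvalues}
For $\xi\in\fp$ let $m_1(\xi)\ge m_2(\xi)$ be the two largest multiplicities of distinct eigenvalues, with $m_2(0):=0$. For $\sigma\in\R$ put
\[
Z_\sigma:=\{\xi\in\fp\mid m_1(\xi)\ge\max(2,\sigma+1)\ \text{ or }\ m_2(\xi)\ge\max(2,\sigma)\}.
\]
This is a cone, invariant under conjugation by $\O(n)$. It is closed: if two eigenvalues of multiplicity at least $\max(2,\sigma)$ merge, the resulting multiplicity is at least $\max(2,\sigma+1)$.

\begin{lemma}\label{lem:singular}
If $\pi$ is not generic and $2\theta(\pi)\ge\sigma$, then $\diag(\Im\lambda_\pi)\in Z_\sigma$.
\end{lemma}

\begin{proof}
As $\theta<1/2$, the maximum defining $\theta(\pi)$ is attained in a block $i$ with $b_i\ge2$. By \eqref{eq:param}, $\Im\lambda_\pi$ contains $a_i$ disjoint groups of $b_i$ equal entries. If $a_i=1$ then $\tau_i$ is a unitary character, so $b_i-1=2\theta(\pi)\ge\sigma$ and the first condition holds. If $a_i\ge2$ then $b_i\ge2\theta(\pi)\ge\sigma$. Take two of the groups. The first condition holds if their values agree, and the second holds otherwise.
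\end{proof}

\subsection{Properties of the Energy}

\begin{lemma}\label{lem:energy}
Let $\mu\ge0$ be finitely supported.
\begin{enumerate}
\item $E(\mu,\varepsilon)$ is non-decreasing in $\mu$ and non-increasing in $\varepsilon$, and $E(T_N\mu,\varepsilon)\le E(\mu,\varepsilon)$.
\item $E(\mu,\varepsilon/2)\ll E(\mu,\varepsilon)$.
\item For $\varepsilon\le1$,
\[
E(\mu,\varepsilon)\ll\varepsilon^{-d}\iint\#\{\gamma\in\PGL_n(\Z)\mid\dist(\gamma x,y)\le2\varepsilon\}\d\mu(x)\d\mu(y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because the heat kernel is positive, and $T_N$ and the heat flow are commuting contractions. By the parabolic Harnack inequality \cite{LY}, the heat kernel of $\H^n$ satisfies
\[
h_t(x,y)\ll h_{4t}(x',y)\qquad(0<t\le1,\ \dist(x,x')\le\sqrt t).
\]
Taking $x'=x$ gives (2). Averaging over $x'$ gives $e^{-\varepsilon^2\Delta}\mu\ll e^{-4\varepsilon^2\Delta}G$, where $G$ is the convolution of $\mu$ with the normalized indicator function of the $\varepsilon$-ball. So $E(\mu,\varepsilon)\ll\|G\|_2^2$, and unfolding gives (3).
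\end{proof}

\section{Reduction to an Energy Bound}\label{sec:reduction}

The next lemma is the reduction of \cite[\S5]{JK}, in a form that allows us to discard some of the Hecke points.

\begin{lemma}\label{lem:reduction}
Let $\zeta\ge1$. Suppose that for every $\eta>0$ and every sufficiently small $\varepsilon$ there are a power $Q\ll\varepsilon^{-\zeta/\beta}$ of $p$ and a measure $\mu\ge0$ of mass at least $1/2$, supported on the sublattices of index $Q$ in $L_0$, such that $E(\mu,\varepsilon)\ll_\eta\varepsilon^{-\eta}$. Then $\kappa(x_0)\le\zeta$.
\end{lemma}

\begin{proof}
Let $m$ be the invariant probability measure on $\X:=\SL_n(\Z)\backslash\H^n$. Let $S_N\subset\X$ be the set of points within $\varepsilon$ of some $\gamma x_0$, with $\gamma$ integral of determinant $N$. A proportion $\gg1$ of the mass of $h_{\varepsilon^2}(x,\cdot)$ lies within $\varepsilon$ of $x$. So $e^{-\varepsilon^2\Delta}\mu$ has mass $\gg1$ on the image of $S_Q$ in $\X_0$, and Cauchy--Schwarz gives $m(S_Q)\gg_\eta\varepsilon^\eta$.

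The operator $T_N$ is also defined on $\X$. There is $\alpha>0$ such that its norm on the functions of mean zero in $L^2(\X)$ is $\ll N^{-\alpha}$; see \cite{COU} and \cite[Lemma 5.8]{JK}. Choose $N\asymp\varepsilon^{-\eta/\alpha}$ with $QN=p^{nk}$ for an integer $k$. The function $T_N1_{S_Q}/m(S_Q)$ vanishes outside $S_{QN}$, so
\[
m(\X\setminus S_{QN})\le\Big\|T_N\Big(\frac{1_{S_Q}}{m(S_Q)}-1\Big)\Big\|_2^2\ll\frac{N^{-2\alpha}}{m(S_Q)}\ll_\eta\varepsilon^\eta.
\]
If $\gamma$ is integral of determinant $p^{nk}$, then $p^{-k}\gamma\in\SL_n(\Z[1/p])$ has height at most
\[
k\le\Big(\zeta\,\frac{n+2}{2n}+\frac\eta{n\alpha}\Big)\log_p(\varepsilon^{-1})+O(1).
\]
The Borel--Cantelli lemma along $\varepsilon=2^{-i}$ now gives $\kappa(x,x_0)\le\zeta+O(\eta)$ for almost every $x$. Let $\eta\to0$.
\end{proof}

\section{Measures on Matrices with Multiple Eigenvalues}\label{sec:euclid}

\begin{prop}\label{prop:euclid}
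Let $\nu$ be an $\O(n)$-invariant probability measure on $\fp$, supported on $Z_\sigma$. Assume that $\phi(z):=\int e^{i\langle z,\xi\rangle}\d\nu(\xi)$ is non-negative on $\fp$. Then for all $\delta>0$ and $R\ge1$,
\[
\int e^{-R^2|\xi|^2}\d\nu(\xi)\gg_{\nu,\delta}R^{\sigma/\beta-d-\delta}.
\]
\end{prop}

\begin{proof}
All constants may depend on $\nu$ and $\delta$. We may assume that $\delta$ is small and $R$ is large.

\emph{Step 1: coordinates.} Choose $\xi_0\in\supp(\nu)$ with as many distinct eigenvalues as possible, and write $m_i=m_i(\xi_0)$. Put $r=1$ if $m_1\ge\max(2,\sigma+1)$. Otherwise put $r=2$, in which case $m_2\ge\max(2,\sigma)$. Let $V_1,\dots,V_r$ be distinct eigenspaces of $\xi_0$ of dimensions $m_1,\dots,m_r$, and let $V_0$, which may be zero, be the orthogonal complement of their sum. We write matrices in blocks with respect to $V_0,\dots,V_r$.

Decompose $\fp=\fc\oplus\fq\oplus\fz$ orthogonally, as follows. The space $\fc$ consists of the block diagonal matrices which vanish on $V_0$ and have trace zero on each $V_i$. The space $\fq$ consists of the matrices with zero diagonal blocks, and $\fz$ is the orthogonal complement of $\fc\oplus\fq$. Put $c=\dim\fc$ and $h=\dim\fq$. Then $h$ is also the codimension of the block diagonal subgroup $K_0$ in $\O(n)$. We claim that
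\begin{equation}\label{eq:numerology}
2c+h\ge\sigma(n+2).
\end{equation}
If $r=1$, then $2c=m_1(m_1+1)-2$ and $h=m_1(n-m_1)$, so
\[
2c+h=(m_1-1)(n+2)+(n-m_1)\ge\sigma(n+2).
\]
If $r=2$, then $2c+h=(m_1+m_2)(n+1)-m_1m_2-4$. Since $n\ge m_1+m_2$ and $m_1\ge m_2\ge2$,
\[
2c+h-m_2(n+2)=m_1(n+1-m_2)-m_2-4\ge m_1^2-4\ge0.
\]
This proves \eqref{eq:numerology}.

\emph{Step 2: curvature.} We claim that for a small ball $U$ around $\xi_0$,
\begin{equation}\label{eq:curvature}
|\xi_\fc|\ll|\xi_\fq|^2\qquad(\xi\in U\cap\supp(\nu)).
\end{equation}
By the choice of $\xi_0$, no eigenvalue splits when we pass from $\xi_0$ to such a $\xi$. For $1\le i\le r$ let $t$ be the eigenvalue of $\xi$ near that of $\xi_0$ on $V_i$. It has multiplicity $m_i$. Write $\xi=\left(\begin{smallmatrix}A&B\\B^\top&C\end{smallmatrix}\right)$ with respect to $V_i\oplus V_i^\perp$. Then $C-t$ has a bounded inverse, and $\xi-t$ has a kernel of dimension $m_i$. So the Schur complement vanishes, that is, $A-t=B(C-t)^{-1}B^\top$. The traceless part of $A$ is therefore $O(|B|^2)$, which gives \eqref{eq:curvature}.

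Let $\chi_0\ge0$ be smooth, supported in $U$, and equal to $1$ near $\xi_0$. Put
\[
\chi(\xi):=\chi_0(\xi_\fc+\xi_\fz+R^{1/2}\xi_\fq).
\]
On the support of $\chi$ we have $\xi\in U$ and $|\xi_\fq|\ll R^{-1/2}$. Every $\xi$ in a small fixed neighborhood of $\xi_0$ is conjugate to a block diagonal matrix $\xi'$ close to $\xi_0$. We have $\chi(k\xi'k^{-1})=1$ whenever $k$ lies within a small multiple of $R^{-1/2}$ of a small fixed neighborhood of the identity in $K_0$. These $k$ have measure $\gg R^{-h/2}$. Since $\nu$ is invariant and $\xi_0\in\supp(\nu)$, we get
\begin{equation}\label{eq:slab}
\int\chi\d\nu\gg R^{-h/2}.
\end{equation}

\emph{Step 3: one wave packet.} As $m_i\ge2$ for $1\le i\le r$, there are arbitrarily small elements of $\fc$ whose diagonal blocks have pairwise disjoint spectra. So we can fix a closed ball $\calB\subset\fc$, as close to $0$ as we wish, such that for all $z,z'\in\calB$ and $i\ne j$ the blocks $z_{jj}$ and $z'_{ii}$ have disjoint spectra. By \eqref{eq:curvature}, we may arrange that $|\langle z,\xi\rangle|\le1$ for all $z\in R\calB$ and $\xi\in\supp(\chi)\cap\supp(\nu)$. For $z\in R\calB$, \eqref{eq:slab} and Fourier inversion then give
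\begin{align*}
R^{-h/2}&\ll\Big|\int\chi(\xi)e^{i\langle z,\xi\rangle}\d\nu(\xi)\Big|\\
&\ll_JR^{-h/2}\int_\fp\frac{\phi(y)\d y}{(1+|y_\fc-z|+|y_\fz|+R^{-1/2}|y_\fq|)^J}
\end{align*}
for every $J$. Define
\[
\Omega:=\{y\in\fp\mid\dist(y_\fc,R\calB)+|y_\fz|+R^{-1/2}|y_\fq|\le R^\delta\},
\]
and integrate over $z\in R\calB$. Since $\phi\le1$, the contribution of $y\notin\Omega$ is negligible for large $J$. We obtain
\begin{equation}\label{eq:packet}
\int_\Omega\phi(y)\d y\gg R^c.
\end{equation}

\emph{Step 4: rotating the packet.} Suppose that $y$ and $y'=kyk^{-1}$ both lie in $\Omega$, with $k\in\O(n)$. For $i\neq j$, the $(i,j)$ block of the equation $ky=y'k$ gives
\[
k_{ij}y_{jj}-y'_{ii}k_{ij}=O(R^{1/2+\delta}).
\]
The spectra of the symmetric matrices $y_{jj}$ and $y'_{ii}$ are at distance $\gg R$, so $k_{ij}\ll R^{\delta-1/2}$. Thus $k$ lies within $O(R^{\delta-1/2})$ of $K_0$. It follows that for every $y\in\fp$ the set $\{k\mid kyk^{-1}\in\Omega\}$ has measure $\ll R^{h(\delta-1/2)}$, and it is empty unless $|y|\ll R$. We average \eqref{eq:packet} over the conjugates of $\Omega$. Since $\phi$ is invariant and non-negative, we get
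\[
R^{c+h/2-h\delta}\ll\int_\fp e^{-|y|^2/(4R^2)}\phi(y)\d y\asymp R^d\int e^{-R^2|\xi|^2}\d\nu(\xi).
\]
By \eqref{eq:numerology}, $c+h/2\ge\sigma/\beta$. As $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Applying the Spectral Decomposition}\label{sec:spectral}

\subsection{Proof of Theorem~\ref{thm:smoothing}}
We may assume $\mu\ne0$ and $\eta<1/(4n)$. It is enough to prove the bound with $N^{O(\sqrt\eta)}$ in place of $N^\eta$.

\emph{Step 1: iterating one operator.} By \eqref{eq:deg} and \eqref{eq:scalars} we can fix a large power $P$ of $p$ such that
\begin{equation}\label{eq:P}
\deg(P)\le P^{n-1+\eta},\qquad|t_\pi(P)|^2\le P^{2\theta(\pi)+1-n+\eta}\quad\text{for all }\pi.
\end{equation}
For integers $x,j\ge0$ and real $y\ge0$ put
\[
f(x,y):=\log_PE(T_P^x\mu,\varepsilon P^{\beta y}),\qquad g(j):=\max_{0\le y\le j}\big(f(0,y)-\omega(j-y)\big).
\]
By Lemma~\ref{lem:energy}(1), $f$ is non-increasing in both variables. We will show that there is $j_0$, independent of $\mu$ and $\varepsilon$, such that
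\begin{equation}\label{eq:claim}
f(j,0)\le g(j)+(n^2+7)\sqrt\eta\,j\qquad(j\ge j_0).
\end{equation}
This implies the theorem. Indeed, for $j<j_0$ we have $f(j,0)\le f(0,0)\le g(j)+nj_0$. Write $N=P^jN'$ with $1\le N'<P$. Every sublattice of index $N$ in $L$ occurs in $T_{N'}T_P^j\delta_L$, so \eqref{eq:deg} and \eqref{eq:P} give $T_N\mu\ll N^\eta T_{N'}T_P^j\mu$. Hence
\[
E(T_N\mu,\varepsilon)\ll N^{2\eta}P^{f(j,0)}\ll_\eta N^{O(\sqrt\eta)}P^{g(j)},
\]
which is the required bound, with $M=P^y$.

\emph{Step 2: an extremal scale.} Suppose that \eqref{eq:claim} fails along a sequence of triples $(\mu,\varepsilon,j)$ with $j\to\infty$. All limits below are taken along this sequence, and we pass to subsequences freely. Let $(x,y)$ maximize
\[
\Phi(x,y):=f(x,y)-4\eta x-\frac{(j-x-y)^2}{\eta j}.
\]
A maximum exists because $f$ is continuous in $y$ and bounded above by $f(0,0)$. Comparing with $(j,0)$ gives
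\begin{equation}\label{eq:large}
f(x,y)\ge\Phi(x,y)\ge g(j)+(n^2+3)\sqrt\eta\,j.
\end{equation}
Since $g(j)\ge f(0,0)-nj$, the last term of $\Phi(x,y)$ has absolute value at most $nj$. Therefore
\begin{equation}\label{eq:near}
|j-x-y|\le\sqrt{n\eta}\,j,\qquad\text{and so}\quad x\le2j.
\end{equation}
It follows that $f(0,y)-\omega x\le g(j)+n^2\sqrt\eta\,j$. For $y\le j$ this uses the definition of $g$, and for $y>j$ it uses $f(0,y)\le f(0,j)\le g(j)$. Together with \eqref{eq:large} we get
\begin{equation}\label{eq:excess}
f(x,y)\ge f(0,y)-\omega x+3\eta j.
\end{equation}
As $f(x,y)\le f(0,y)$, this forces $x\to\infty$. We also have $\varepsilon':=\varepsilon P^{\beta y}\to0$. Otherwise, along a subsequence, Lemma~\ref{lem:energy}(2) gives $E(\mu,\varepsilon')\ll E(\mu,1)\le P^{f(0,j)}$. Then $f(x,y)\le g(j)+O(1)$, contrary to \eqref{eq:large}.

By \eqref{eq:near} we may assume that $2(j-x-y)/(\eta j)$ converges to some $w\in\R$. For a fixed integer $t\ge1$, comparing $\Phi(x,y)$ with $\Phi(x-t,y)$ and $\Phi(x,y+t)$ gives
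\begin{align}
f(x-t,y)-f(x,y)&\le(w-4\eta)t+o(1),\label{eq:hecke-slope}\\
f(x,y+t)-f(x,y)&\le-wt+o(1).\label{eq:real-slope}
\end{align}

\emph{Step 3: locating the spectrum.} Let
\[
F:=e^{-\varepsilon'^2\Delta}T_P^x\mu\ge0,\qquad\nu_j:=\nu_F/\|F\|_2^2,\qquad\sigma:=n-1-w+2\eta.
\]
By \eqref{eq:P}, \eqref{eq:near} and \eqref{eq:excess},
\[
\nu_j\{\pi\text{ generic}\}\le P^{(\eta-\omega)x+f(0,y)-f(x,y)}\le P^{-\eta j}\to0.
\]
If $2\theta(\pi)<\sigma$ then $|t_\pi(P)|^2\le P^{3\eta-w}$. So for each fixed $t$, \eqref{eq:hecke-slope} gives
\[
\nu_j\{2\theta(\pi)<\sigma\}\le P^{(3\eta-w)t+f(x-t,y)-f(x,y)}\le P^{-\eta t+o(1)}.
\]
As $t$ is arbitrary, this mass tends to zero too. By Lemma~\ref{lem:singular},
\begin{equation}\label{eq:concentration}
\nu_j\{\pi\mid\diag(\Im\lambda_\pi)\in Z_\sigma\}\to1.
\end{equation}

\emph{Step 4: passing to the limit.} Push $\nu_j\times\mathrm dk$ forward to $\fp$ by the map
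\[
(\pi,k)\mapsto\varepsilon'k^{-1}\diag(\Im\lambda_\pi)k,\qquad k\in\O(n).
\]
The resulting probability measures are tight, by \eqref{eq:scalars} and because Lemma~\ref{lem:energy}(2) gives
\[
\int e^{\varepsilon'^2\Delta_\pi}\d\nu_j(\pi)\le\frac{E(T_P^x\mu,\varepsilon'/2)}{E(T_P^x\mu,\varepsilon')}\ll1.
\]
We may therefore assume that they converge weakly to an $\O(n)$-invariant probability measure $\nu$. By \eqref{eq:concentration}, $\nu$ is supported on the closed cone $Z_\sigma$. Since $F\ge0$, \eqref{eq:coefficient} and \eqref{eq:flat} show that for all $z\in\fp$,
\[
\int e^{i\langle z,\xi\rangle}\d\nu(\xi)=\lim\frac{\langle F(\cdot\exp(\varepsilon'z)),F\rangle}{\|F\|_2^2}\ge0.
\]
So Proposition~\ref{prop:euclid} applies. With $R=2P^{\beta t}$ and $\delta=\eta/\beta$ it gives
\[
\lim P^{f(x,y+t)-f(x,y)}=\int e^{-2(P^{2\beta t}-1)|\xi|^2}\d\nu(\xi)\gg P^{(\sigma+1-n-\eta)t}=P^{(\eta-w)t},
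\]
with a constant independent of $t$. By \eqref{eq:real-slope} the left-hand side is at most $P^{-wt}$. For large $t$ this is a contradiction, which proves \eqref{eq:claim}. \qed

\subsection{Proof of Theorem~\ref{thm:GRC}}
Lemma~\ref{lem:energy}(3) gives $E(\delta_{L_0},\varepsilon)\ll1+\varepsilon^{-d}$. Since $\beta d=n-1$, Theorem~\ref{thm:smoothing} with $\theta=0$ yields
\[
E(T_Q\delta_{L_0},\varepsilon)\ll_\eta Q^\eta(1+\varepsilon^{-d}Q^{1-n}).
\]
Take $Q\asymp\varepsilon^{-1/\beta}$ and apply Lemma~\ref{lem:reduction} with $\zeta=1$. \qed

\section{Counting Close Pairs of Hecke Points}\label{sec:count}

Let $D\ge1$. We call a sublattice of index $q$ in $L_0$ \emph{$D$-balanced} if it has a basis of vectors of length at most $Dq^{1/n}$. This section proves the following estimate, which uses no spectral theory.

\begin{prop}\label{prop:count}
Let $q$ be a power of $p$, and let $\mu=q^{1-n}\sum_L\delta_L$, where $L$ runs over any set of $D$-balanced sublattices of index $q$ in $L_0$. Then for every $\eta>0$,
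\[
E(\mu,q^{-2/n})\ll_\eta D^{2n^2}q^{2d/n+1-n+\eta}.
\]
\end{prop}

Let $H=\O(n,n)$ be the isometry group of the form $|u|^2-|v|^2$ on $\R^n\oplus\R^n$, and let $K=\O(n)\times\O(n)\subset H$. For $Y\ge1$, let $a_Y\in H$ act by $Y$ on the vectors $(u,-u)$ and by $Y^{-1}$ on the vectors $(u,u)$.

\subsection{An Integral Estimate}

\begin{lemma}\label{lem:integral}
Let $1\le i\le2n-1$ and $0<s\le n-1+|n-i|$. For all $Y\ge1$ and all decomposable $0\ne w\in\bigwedge^i\R^{2n}$,
\[
\int_K|a_Ykw|^{-s}\d k\ll|w|^{-s}.
\]
\end{lemma}

\begin{proof}
The Hodge star exchanges $i$ with $2n-i$ and $a_Y$ with $a_Y^{-1}$, which is conjugate to $a_Y$ under $K$. So we may assume $i\le n$. We may also assume $|w|=1$ and, by Jensen's inequality, $s=2n-1-i$.

Let $\Pi$ be the subspace defined by $w$. For $k=(k_1,k_2)$ let $J_k\colon\Pi\to\R^n$ be the map $(u,v)\mapsto k_1u-k_2v$. For $e\in\Pi$ we have $|a_Yke|^2\gg Y^{-2}(|e|^2+Y^4|J_ke|^2)$. Therefore
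\begin{equation}\label{eq:gauss}
|a_Ykw|^{-s}\ll Y^{is}\det(1+Y^4J_k^\top J_k)^{-s/2}=Y^{is}\,\mathbb E\exp\big(-\tfrac12Y^4|J_kG|^2\big),
\end{equation}
where $G\colon\R^s\to\Pi$ is a standard Gaussian matrix and $|J_kG|$ is the Hilbert--Schmidt norm. Let $r=\min(i,s)=\min(i,n-1)$, and let $\sigma_1\ge\dots\ge\sigma_r$ be the singular values of $G$. There are orthonormal vectors $(u_j,v_j)\in\Pi$, depending only on $G$, with $|J_kG|^2=\sum_j\sigma_j^2|k_1u_j-k_2v_j|^2$.

We claim that for $0<\delta_1\le\dots\le\delta_r$, the set of $k$ such that $|k_1u_j-k_2v_j|\le\delta_j$ for all $j$ has measure $\ll\prod_j\delta_j^{n-j}$. We may drop the conditions in which $\delta_j$ exceeds a small constant. If the remaining conditions can be satisfied, then the Gram matrices of the corresponding $u_j$ and of the corresponding $v_j$ are close to each other. Their sum is the identity, so the vectors $\sqrt2u_j$ are nearly orthonormal. Given $k_2$ and $k_1u_1,\dots,k_1u_{j-1}$, the vector $k_1u_j$ is then uniformly distributed on a sphere of dimension $n-j$ and radius $\asymp1$. This proves the claim.

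Apply the claim with $\delta_j=t/(Y^2\sigma_j)$ for $t=1,2,\dots$, and sum with weights $e^{-(t-1)^2/2}$. Since $2\sum_{j\le r}(n-j)=is$, \eqref{eq:gauss} gives
\[
\int_K|a_Ykw|^{-s}\d k\ll\mathbb E\prod_{j\le r}\sigma_j^{j-n}.
\]
The joint density of the singular values is a constant multiple of
\[
\prod_je^{-\sigma_j^2/2}\sigma_j^{|s-i|}\prod_{j<j'}(\sigma_j^2-\sigma_{j'}^2)\le\prod_je^{-\sigma_j^2/2}\sigma_j^{2n-1-2j}.
\]
The expectation is therefore finite, as $n-1-j\ge0$ for $j\le r$.
\end{proof}

\subsection{Moments of the Height Functions}
For a lattice $\Lambda\subset\R^{2n}$ of covolume $1$, let $1/\alpha_i(\Lambda)$ be the least covolume of a sublattice of rank $i$. In particular $\alpha_0=\alpha_{2n}=1$. Put
\[
s_i:=\frac{2n(n-1)}{2n-|n-i|}\qquad(0\le i\le2n).
\]
Then $1/s_i$ is concave in $i$, and
\begin{equation}\label{eq:exponents}
s_i\le n-1+|n-i|,\qquad s_n=n-1,\qquad s_i\ge n\quad\text{for }i\ge n+2.
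\end{equation}

\begin{lemma}\label{lem:moments}
For all $i$ and $\eta>0$ we have $\int_K\alpha_i(a_Yk\Lambda)^{s_i}\d k\ll_{\Lambda,\eta}Y^\eta$.
\end{lemma}

\begin{proof}
We follow the method of \cite[\S5]{EMM}. Fix a large $Y_0$ and put
\[
\tilde\alpha_i:=Y_0^{-ni(2n-i)}\alpha_i,\qquad\Psi:=\sum_{i=0}^{2n}\tilde\alpha_i^{s_i}\ge1,\qquad\calA_Y\Psi(\Lambda):=\int_K\Psi(a_Yk\Lambda)\d k.
\]
The constants $C_1,C_2$ below depend only on $n$.

Let $0<i<2n$, and let $w\in\bigwedge^i\Lambda$ represent a sublattice of least covolume. Let $w'$ represent another primitive sublattice of rank $i$. The intersection and the sum of the two have ranks $i-j$ and $i+j$ for some $j\ge1$. The product of their covolumes is at most $|w||w'|\le|w'|^2$, by \cite[Lemma 5.6]{EMM}. Hence $|w'|^{-2}\le\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)$. Using $|a_{Y_0}kw'|\ge Y_0^{-n}|w'|$ and the concavity of $1/s_i$, we get
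\[
Y_0^{-ni(2n-i)}|a_{Y_0}kw'|^{-1}\le Y_0^{n-nj^2}\big(\tilde\alpha_{i-j}(\Lambda)\tilde\alpha_{i+j}(\Lambda)\big)^{1/2}\le\Psi(\Lambda)^{1/s_i}.
\]
To $w$ itself we apply Lemma~\ref{lem:integral}. Together these give
\begin{equation}\label{eq:onestep}
\calA_{Y_0}\Psi\le C_1\Psi.
\end{equation}

Next we show that for all $Y,Y'\ge1$,
\begin{equation}\label{eq:semigroup}
\calA_{YY'}\Psi\le C_2\,\calA_{Y'}\calA_Y\Psi.
\end{equation}
Let $P^-\subset H$ be the parabolic subgroup of those $b$ for which $a_Yba_Y^{-1}$ stays bounded as $Y\to\infty$, and let $U^+$ be the unipotent radical of the opposite parabolic. Every $k$ in a fixed neighborhood of the identity in $K$ can be written $k=bu$ with bounded $b\in P^-$ and $u\in U^+$. The element $a_{Y'}^{-1}ua_{Y'}$ is bounded, so it equals $b'k'$ with $b'\in P^-$ bounded and $k'\in K$. Then
\[
a_Yka_{Y'}=(a_Yba_Y^{-1})(a_{YY'}b'a_{YY'}^{-1})\,a_{YY'}k'.
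\]
The two factors in parentheses are bounded, so they change $\Psi$ by a factor which is bounded independently of $Y_0$. Hence $\int_K\Psi(a_Yka_{Y'}k''\Lambda)\d k''\gg\calA_{YY'}\Psi(\Lambda)$ for these $k$, and \eqref{eq:semigroup} follows by integrating over $k$.

By \eqref{eq:onestep} and \eqref{eq:semigroup}, $\calA_{Y_0^l}\Psi\le(C_1C_2)^l\Psi$ for all $l$. Choose $Y_0$ with $Y_0^\eta\ge C_1C_2$. Replacing $Y$ by the nearest power of $Y_0$ changes $\calA_Y\Psi$ by a factor $O_\eta(1)$, so the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}
Put $Y=q^{1/n}$ and $\varepsilon=Y^{-2}$. Let $\mathcal N$ be the number of pairs $(L,g)$, where $L\subset L_0$ is $D$-balanced of index $q$, the map $g\in\GL_n(\R)$ lies within $O(\varepsilon)$ of $\O(n)$, and $gL\subset L_0$ has index $q$. By Lemma~\ref{lem:energy}(3), $E(\mu,\varepsilon)\ll\varepsilon^{-d}q^{2-2n}\mathcal N$. So we must show that
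\begin{equation}\label{eq:N}
\mathcal N\ll_\eta D^{2n^2}q^{n-1+\eta}.
\end{equation}

A pair is determined by its graph $\{(v,gv)\mid v\in L\}\subset\Lambda_0:=L_0\oplus L_0$. Suppose $k=(k_1,k_2)\in K$ satisfies $\|k_1-k_2g\|\ll\varepsilon$. Then the image of the graph under $a_Yk$ has a basis of vectors of length at most $CD$, for a constant $C$. These $k$ have measure $\gg\varepsilon^{n(n-1)/2}=q^{1-n}$. Therefore
\[
\mathcal N\ll q^{n-1}\int_K\mathcal N(k)\d k,
\]
where $\mathcal N(k)$ counts the graphs whose image $W$ in $\Lambda:=a_Yk\Lambda_0$ has such a basis. By \eqref{eq:exponents} and Lemma~\ref{lem:moments}, \eqref{eq:N} follows from the bound
\begin{equation}\label{eq:cell}
\mathcal N(k)\ll D^{2n^2}\log(2q)\Big(\alpha_n(\Lambda)^{n-1}+\sum_{j=n+2}^{2n}\alpha_j(\Lambda)^n\Big).
\end{equation}

To prove it, let $V$ be the span of the vectors of $\Lambda$ of length at most $CD$, and let $j=\dim V$. We may assume $\mathcal N(k)>0$, so that $j\ge n$. By Minkowski's second theorem the number of these vectors is $\ll D^j/\mathrm{covol}(\Lambda\cap V)\le D^{2n}\alpha_j(\Lambda)$. If $j\ge n+2$, then \eqref{eq:cell} follows by counting $n$-tuples of them.

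Now let $j\in\{n,n+1\}$. Let $m$ be the index of $W$ in the primitive lattice $\Lambda\cap\R W$, and let $w\in\bigwedge^n(\Lambda\cap V)$ represent the latter. Then
\begin{equation}\label{eq:w}
\alpha_n(\Lambda)^{-1}\le|w|\ll D^n/m.
\end{equation}
Compose $(a_Yk)^{-1}$ with the two projections $\R^n\oplus\R^n\to\R^n$, and pull back the volume form. This gives two linear forms $\ell_1,\ell_2$ on $\bigwedge^nV$, integral on $\bigwedge^n(\Lambda\cap V)$. Since $L$ and $gL$ both have index $q$,
\begin{equation}\label{eq:dets}
|\ell_1(w)|=|\ell_2(w)|=q/m.
\end{equation}
In particular $m$ divides $q$. We claim that for a given $m$ there are $\ll(D^n\alpha_n(\Lambda)/m)^{n-1}$ choices of $w$.

If $j=n$, then $w$ is unique up to sign, and the claim follows from \eqref{eq:w}. Let $j=n+1$. Both projections are surjective on $V$, as $V$ contains $W$, and their kernels in $V$ are distinct lines. So $\ell_1$ and $\ell_2$ are linearly independent, and \eqref{eq:dets} confines $w$ to four affine subspaces of dimension $n-1$. Every element of $\bigwedge^nV$ is decomposable, so distinct points of $\bigwedge^n(\Lambda\cap V)$ are at distance at least $\alpha_n(\Lambda)^{-1}$. The claim now follows from \eqref{eq:w} by packing.

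Given $m$ and $w$, there are at most $\deg(m)\ll m^{n-1}$ choices of $W$. Summing over the $O(\log 2q)$ divisors $m$ of $q$ gives \eqref{eq:cell}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Fix a small $\eta>0$. Implied constants may now depend on $\eta$, except those in exponents. Let $Q$ be a large power of $p$, and put $D=Q^\eta$.

\subsection{Removing the cusp}
For $q\mid Q$ put $\mu_q:=q^{1-n}\sum_L\delta_L$. Here $L$ runs over the sublattices for which $L_0/L$ is cyclic of order $q$ and every lattice $L'$ with $L\subset L'\subset L_0$ is $D$-balanced. By \eqref{eq:deg},
\begin{equation}\label{eq:nested}
\mu_q\ll T_{q/q_0}\mu_{q_0}\qquad(q_0\mid q).
\end{equation}

\begin{lemma}\label{lem:mass}
For large $Q$, the mass of $\mu_Q$ is at least $1/2$.
\end{lemma}

\begin{proof}
The sublattices with cyclic quotient of order $q$ are parametrized by $\mathbb P^{n-1}(\Z/q\Z)$, so there are at least $q^{n-1}$ of them. A uniformly random one contains a given vector of $p^iL_0\setminus p^{i+1}L_0$ with probability at most $p^i/q$. For every $r>0$, the lattice $L_0$ has $\ll r^n$ non-zero vectors of length at most $r$. So the random sublattice contains a non-zero vector of length at most $\delta q^{1/n}$ with probability
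\[
\ll\sum_{i\ge0}(\delta q^{1/n}p^{-i})^n\,\frac{p^i}q\ll\delta^n.
\]
If it contains none, then by Minkowski's second theorem it has a basis of vectors of length $\ll\delta^{1-n}q^{1/n}$. Hence it fails to be $D$-balanced with probability $\ll D^{-1}$.

Now take a uniformly random sublattice with cyclic quotient of order $Q$. For each $q\mid Q$ it lies in a unique sublattice of index $q$, which is uniformly distributed among those with cyclic quotient. So it is omitted from $\mu_Q$ with probability $\ll D^{-1}\log Q=o(1)$.
\end{proof}

\subsection{Bounding the energy}
Put
\[
B(q,\varepsilon):=1+\varepsilon^{-d}q^{1-n}(q\varepsilon^{n/2})^{2\theta}=1+\varepsilon^{n\theta-d}q^{-\omega}.
\]

\begin{prop}\label{prop:final}
For $Q^{-2/n}\le\varepsilon\le1$ we have $E(\mu_Q,\varepsilon)\ll Q^{O(\eta)}B(Q,\varepsilon)$.
\end{prop}

\begin{proof}
For $X\ge1$ define
\[
\calM(X):=1+\sup\Big\{\frac{E(\mu_q,\varepsilon)}{B(q,\varepsilon)}\ \Big|\ q\text{ divides }Q,\ \ \varepsilon\le1,\ \ 1\le q\varepsilon^{n/2}\le X\Big\}.
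\]
We must show that $\calM(Q)\ll Q^{O(\eta)}$. For $(q,\varepsilon)$ as in the supremum, Proposition~\ref{prop:count} gives
\[
E(\mu_q,\varepsilon)\le E(\mu_q,q^{-2/n})\ll Q^{O(\eta)}\varepsilon^{-d}q^{1-n}(q\varepsilon^{n/2})^{2d/n}.
\]
Hence
\begin{equation}\label{eq:base}
\calM(X)\ll Q^{O(\eta)}X^{2d/n}.
\end{equation}

We claim that also
\begin{equation}\label{eq:recursion}
\calM(X)\ll X^\eta\,\calM\big(pX^{n/(n+2)}\big).
\end{equation}
Given $(q,\varepsilon)$, let $q_0$ be the power of $p$ with $1\le q_0\varepsilon^{n/2}<p$, and let $N=q/q_0$, so that $1\le N\le X$. By \eqref{eq:nested} and Theorem~\ref{thm:smoothing}, there is $M\in[1,N]$ such that
\[
E(\mu_q,\varepsilon)\ll X^\eta(N/M)^{-\omega}E(\mu_{q_0},\varepsilon'),\qquad\varepsilon':=\varepsilon M^\beta.
\]
If $\varepsilon'>1$, then $E(\mu_{q_0},\varepsilon')\ll E(\delta_{L_0},1)\ll1$, by \eqref{eq:nested} and Lemma~\ref{lem:energy}(1). If $\varepsilon'\le1$, then $1\le q_0\varepsilon'^{\,n/2}\le pX^{n/(n+2)}$, and so
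\[
E(\mu_{q_0},\varepsilon')\le\calM\big(pX^{n/(n+2)}\big)B(q_0,\varepsilon').
\]
Finally, since $\beta d=n-1$ and $\beta n<2$,
\[
(N/M)^{-\omega}B(q_0,\varepsilon')\le1+\varepsilon^{n\theta-d}q^{-\omega}M^{\theta(\beta n-2)}\le B(q,\varepsilon).
\]
This proves \eqref{eq:recursion}.

Let $X_0=Q$ and $X_{i+1}=pX_i^{n/(n+2)}$, so that $X_i\ll Q^{(n/(n+2))^i}$. Choose $J=J(\eta)$ with $(n/(n+2))^J\le\eta$. Applying \eqref{eq:recursion} $J$ times and then \eqref{eq:base}, we obtain
\[
\calM(Q)\ll Q^{\eta(n+2)/2}\calM(X_J)\ll Q^{O(\eta)}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
Put
\[
\zeta:=\frac{\beta(d-n\theta)}\omega=1+\frac2{n+2}\cdot\frac{2\theta}{n-1-2\theta}.
\]
Given a small $\varepsilon$, let $Q$ be the least power of $p$ with $Q\ge\varepsilon^{-\zeta/\beta}$. Then $\varepsilon\ge Q^{-2/n}$ and $B(Q,\varepsilon)\le2$. By Proposition~\ref{prop:final}, $E(\mu_Q,\varepsilon)\ll\varepsilon^{-O(\eta)}$, and by Lemma~\ref{lem:mass} the mass of $\mu_Q$ is at least $1/2$. As $\eta$ is arbitrary, Lemma~\ref{lem:reduction} gives $\kappa(x_0)\le\zeta$. \qed

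\end{document}
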